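\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\cA}{{\mathcal A}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbG}{\mathbb{G}}
\newcommand{\bbL}{\mathbb{L}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\one}{{\bf 1}}
\newcommand{\too}{\longrightarrow}
\newcommand{\tB}{\widetilde{B}}
\newcommand{\tY}{\widetilde{Y}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\DM}{DM}
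\DeclareMathOperator{\KMM}{KMM}
\DeclareMathOperator{\NChow}{NChow}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\perf}{perf}

\begin{document}

\title{Discriminants of varieties via weight structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this note we use the Chow weight structure to attach a discriminant to every algebraic variety, additively and without resolution of singularities. This invariant is not a function of the motive. We deduce that, over every field of positive characteristic, the localized Grothendieck ring of varieties does not embed into its dimensional completion. We also prove that To\"en's secondary Grothendieck ring does not embed into the Grothendieck ring of noncommutative mixed motives, both in positive characteristic and over $\bbC$.
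\end{abstract}

\maketitle

\section{Discriminants}
Gillet and Soul\'e \cite{GS} proved, in characteristic zero, that the class of the Chow motive of a smooth projective variety extends to a homomorphism on the Grothendieck ring of varieties $K_0(\Var_k)$. Weight structures explain their theorem. A generating family of objects with no positive extensions gives the heart of a bounded weight structure, and every object then has a weight complex with terms in this heart. Bondarko \cite{Bon1,Bon2} applied this idea to Voevodsky's motives in every characteristic, and Tabuada \cite{Weight} to Kontsevich's noncommutative motives. We apply it here to determinants instead of classes. In this way we extend to all varieties an invariant of the Poincar\'e pairing.

Let $k$ be an algebraically closed field and $A$ a polarized simple abelian variety over $k$ such that $F:=\End(A)\otimes\bbQ$ is commutative. Write $x\mapsto\overline{x}$ for the Rosati involution, and put
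$$\Nm:=\{x\overline{x}\mid x\in F^\times\}\,,\qquad \Gamma:=F^\times/\,\bbQ^\times\!\cdot\Nm\,.$$
The category of numerical motives with rational coefficients is semi-simple \cite{Jannsen}. The object $N:=h^1(A)$ is simple, with $\End(N)=F$, and $\Hom(N,N(j))=0$ for $j\neq0$. Given a numerical motive $M$, consider the finite-dimensional $F$-vector space
$$W(M):=\bigoplus_{j\in\bbZ}\Hom(N(j),M)\,.$$
The polarization identifies $N^\vee$ with $N(1)$, and hence $W(M^\vee)$ with the conjugate dual of $W(M)$. For a smooth projective variety $X$, Poincar\'e duality therefore endows $W(X):=W(h(X))$ with a non-degenerate sesquilinear form. Let $\disc(X)\in\Gamma$ be its determinant, and let $\bbL:=[\bbA^1]$.

\begin{theorem}\label{thm:main}
There exists a group homomorphism $\delta:K_0(\Var_k)\to\Gamma$ with the following two properties:
\begin{itemize}
\item[(i)] $\delta([X])=\disc(X)$ for every smooth projective variety $X$;
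\item[(ii)] $\delta(\bbL x)=\delta(x)$ for every $x\in K_0(\Var_k)$.
\end{itemize}
\end{theorem}

By item (ii), $\delta$ extends to $\cM_k:=K_0(\Var_k)[\bbL^{-1}]$. In characteristic zero one can construct $\delta$ from Bittner's presentation \cite{Bittner}. The content of Theorem~\ref{thm:main} lies in positive characteristic, where that presentation is not known; compare with \cite{ASS}, where new measures are obtained assuming weak resolution of singularities. Our substitute for resolution refines Laumon's theorem \cite{Laumon}, that Euler characteristics with and without compact support agree, to an isomorphism of determinant lines. The method is inspired by the Mellin determinants of Loeser and Sabbah \cite{LS}, and it is the reason for dividing by $\bbQ^\times$.

\section{Dimensional completion}
Now let $k$ be any field. Motivic integrals take their values in the following ring, introduced by Kontsevich.

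\begin{definition}
Let $\Fil^m\subset\cM_k$ be the subgroup generated by the classes $[X]\bbL^{-i}$ with $i-\dim X\geq m$. The {\em dimensional completion} of $\cM_k$ is $\widehat{\cM}_k:=\varprojlim_m\cM_k/\Fil^m$.
\end{definition}

Denef and Loeser \cite[\S3.2]{DL} raised the question of whether $\cM_k\to\widehat{\cM}_k$ is injective, that is, whether an identity between classes of varieties obtained by motivic integration already holds in $\cM_k$. The usual cohomological invariants cannot disprove this, since they factor through the image of this map; see \cite{DL,Ekedahl}. We know of no published answer over any field. Theorem~\ref{thm:main} allows us to settle the question in positive characteristic, including over finite fields and over algebraically closed fields.

\begin{theorem}\label{thm:main2}
Let $k$ be any field of characteristic $p>0$. There exist smooth projective curves $C_+$ and $C_-$ over $k$, not connected, such that:
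\begin{itemize}
\item[(i)] $[C_+]=[C_-]$ in $\widehat{\cM}_k$;
\item[(ii)] $[C_+]\neq[C_-]$ in $\cM_k$;
\item[(iii)] $C_+$ and $C_-$ have isomorphic integral Chow motives, and isomorphic noncommutative motives.
\end{itemize}
In particular, the homomorphism $\cM_k\to\widehat{\cM}_k$ is not injective.
\end{theorem}

The two curves are \'etale covers of a common base, and they have isomorphic permutation lattices, as in Prasad's construction of curves with isomorphic Jacobians \cite{Prasad}. The completion does not distinguish such covers, whereas $\delta$ remembers part of the principal polarization. Its value on $[C_+]-[C_-]$ is a regulator constant in the sense of T.~and V.~Dokchitser \cite{DD}. Items (ii) and (iii) also show that $\delta$ does not factor through the Grothendieck group of motives. We do not treat the question of Denef and Loeser in characteristic zero.

\section{Secondary \texorpdfstring{$K$}{K}-theory}
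To\"en's secondary Grothendieck ring $K_0^{(2)}(k)$ is generated by the smooth and proper dg categories, with one relation for each semi-orthogonal decomposition. In this form it goes back to Bondal, Larsen and Lunts \cite{BLL}; see \cite{Secondary} for the comparison. Let $\KMM_k$ and $\NChow_k$ be the categories of noncommutative mixed motives and of noncommutative Chow motives. Taking motives gives a ring homomorphism
\begin{equation}\label{eq:secondary}
K_0^{(2)}(k)\too K_0(\KMM_k)\simeq K_0(\NChow_k)\,,
\end{equation}
where the isomorphism comes from the weight structure of \cite{Weight}. The target has been proposed as a motivic version of secondary $K$-theory \cite{CT,HSS}. To our knowledge, it was not known whether \eqref{eq:secondary} has a kernel.

\begin{theorem}\label{thm:main3}
If $k$ has positive characteristic, or if $k=\bbC$, then the homomorphism \eqref{eq:secondary} is not injective.
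\end{theorem}

Thus the class of a dg category in $K_0^{(2)}(k)$ is not determined by its motive. The additional information is a determinant of the Euler form. The closest earlier work is that of Bernardara and Tabuada \cite{BT}, who relate semi-orthogonal decompositions to polarized intermediate Jacobians.

\section{Proofs}

\subsection*{Proof of Theorem~\ref{thm:main}}
Let $\DM(X)$ be the stable $\infty$-category of constructible motives with rational coefficients over a variety $X$. We use the six operations, with localization, base change, purity and Verdier duality, together with the following facts; see \cite{CD}.
\begin{itemize}
\item[(1)] As a thick subcategory, $\DM(X)$ is generated by the Tate twists of the objects $g_*\one$, with $g:Y\to X$ projective.
\item[(2)] If $g$ is finite and surjective, with smooth target, then $\one\to g_*\one$ is a split monomorphism.
\item[(3)] If $X$ is smooth and connected, then $\End(\one)=\bbQ$. Every unit $f$ on $X$ has a Kummer class $\{f\}:\one(-1)[-1]\to\one$, and $\{ff'\}=\{f\}+\{f'\}$.
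\end{itemize}
Chow motives generate $\DM(k)$ and have no positive extensions, so they form the heart of a bounded weight structure \cite{Bon2}. The associated weight complex is an exact symmetric monoidal functor from $\DM(k)$ to the $\infty$-category of bounded complexes of Chow motives \cite{Sosnilo,Aoki}. Applying $W$ termwise, we obtain an exact functor
$$\omega:\DM(k)\too D^b(F)\,.$$
It is invariant under the twist $(1)[2]$, it takes duals to conjugate duals, and it sends the motive of a smooth projective variety $X$ to $W(X)$.

Put $\lambda(M):=\det\omega(M)$. {\em All isomorphisms between $F$-lines are considered up to a factor in $\bbQ^\times$}; in particular, signs play no role. By \cite{KM}, $\lambda$ is multiplicative on cofiber sequences, compatibly with filtrations and with $3\times3$ diagrams. For a variety $U$ with structure map $p_U$ and for $E\in\DM(U)$, we write
$$\lambda_c(U,E):=\lambda(p_{U!}E)\,,\qquad\lambda(U,E):=\lambda(p_{U*}E)\,,$$
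and we omit $E$ when $E=\one$. Our first goal is to identify these two lines.

We begin with some linear algebra. Let $V$ be a finite-dimensional $\bbQ$-vector space and $\Lambda(V)$ the exterior $F$-algebra on $V$, with $V$ placed in cohomological degree $-1$. By a {\em module} we mean a dg $\Lambda(V)$-module with finite-dimensional cohomology. By truncating semi-free resolutions, we may represent modules, their morphisms and their cofiber sequences by finite-dimensional modules, maps and short exact sequences.

Fix an embedding $F\subset\overline{\bbQ}$. Given a finite-dimensional module $(C,d)$ and $v\in V\otimes\overline{\bbQ}$, consider the $\bbZ/2$-graded complex $C_v:=(C\otimes_F\overline{\bbQ},d+v)$. When $C_v$ is acyclic, its torsion is a generator $\tau(C,v)$ of $\det(C)\otimes_F\overline{\bbQ}$, and it is multiplicative on short exact sequences. We call $C$ {\em rational} if $C_v$ is acyclic for all $v$ outside a finite union of hyperplanes defined over $\bbQ$.

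\begin{proposition}\label{prop:torsion}
The following holds:
\begin{itemize}
\item[(a)] The acyclicity of $C_v$ and the torsion $\tau(C,v)$ are invariant under quasi-isomorphisms of modules.
\item[(b)] If $C$ is rational, and $v,v'\in V$ are such that $C_v$ and $C_{v'}$ are acyclic, then $\tau(C,v)/\tau(C,v')\in\bbQ^\times$.
\item[(c)] If $C=C_0\oplus vC_0$ is induced from a complex $C_0$ to the exterior algebra on $v$, then $C_v$ is acyclic and $\tau(C,v)$ is the tautological generator of $\det(C_0)\otimes\det(C_0)^{-1}$.
\end{itemize}
\end{proposition}
\begin{proof}
For (a), pass to the cone and suppose that $dh+hd=1$. Then $1+vh$ is unipotent and $(d+v)(1+vh)=(1+vh)d$. Hence $d+v$ is acyclic and has the same torsion as $d$.

For (b), note that $\tau(C,-)$ is a rational function, regular and non-zero on the open set where $C_v$ is acyclic. It is therefore a constant times $\prod_j\ell_j^{m_j}$, where the $\ell_j$ are distinct rational linear forms which vanish neither at $v$ nor at $v'$.

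For (c), filter by the degree in $C_0$. On the graded pieces the differential is $v:C_0\to vC_0$.
\end{proof}

Let $U$ be a smooth variety, $f_1,\ldots,f_r$ units on $U$, and $V$ the $\bbQ$-vector space with basis $f_1,\ldots,f_r$. The Kummer classes define a map of commutative algebras $\Sym(V\otimes\one(-1)[-1])\to\one$ in $\DM(U)$. So every $E\in\DM(U)$ is naturally a module over the source, which is pulled back from $\DM(k)$. Given an open immersion $j:U\to X$ and a locally closed immersion $i:S\to X$ disjoint from $U$, put
$$C(S,E):=\omega(p_{S!}\,i^*j_*E)\,.$$
The functor $\omega$ is the composite of a symmetric monoidal functor, with values in complexes of numerical motives modulo Tate twists, and of the $\bbQ$-linear functor $\Hom(N,-)$. The first one sends $\one(-1)[-1]$ to $\one[1]$. Hence $E\mapsto C(S,E)$ is an exact functor with values in $\Lambda(V)$-modules. It is unchanged if we replace $X$ by an open neighborhood of $S$.

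\begin{proposition}\label{prop:rational}
Suppose that one of the units, say $f$, extends to a regular function on $X$ which vanishes on $S$. Then $C(S,E)$ is rational and $C(S,E)_f$ is acyclic.
\end{proposition}
\begin{proof}
Both properties are stable under Tate twists, shifts, cones and direct summands. By (1) we may assume that $E=g_*\one$, with $g:Y\to U$ projective. We argue by induction on $\dim Y$, so we may assume that $Y$ is integral.

By de Jong's theorem \cite[Thm.~4.1]{deJong}, $Y$ has an alteration $Y'$ which is the preimage of $U$ under a proper map $\overline{g}:\overline{Y}'\to X$, where $\overline{Y}'$ is smooth and $D:=\overline{Y}'\setminus Y'$ is a strict normal crossings divisor. The alteration is finite over a dense smooth open subset of $Y$. By (2), localization and the induction hypothesis, it suffices to treat $Y'$.

Let $j'$ be the inclusion of $Y'$ in $\overline{Y}'$. By proper base change and localization, $C(S,E)$ has a finite filtration whose graded pieces are the modules $\omega(p_{S'!}(j'_*\one)|_{S'})$. Here $S'\subset\overline{g}^{-1}(S)$ is locally closed, and we may assume that it lies in the intersection of components $D_1,\ldots,D_c$ of $D$ and in an open subset where $D=\{x_1\cdots x_c=0\}$, with $x_a$ an equation of $D_a$.

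By purity, $(j'_*\one)|_{S'}$ is the free commutative algebra on the classes $\{x_1\},\ldots,\{x_c\}$. An element $v\in V\otimes\overline{\bbQ}$ acts by
$$\textstyle\sum_a\ord_{D_a}(v)\{x_a\}+u\,,$$
where $u$ is a combination of Kummer classes of units on this open subset, and so factors through $\one$. If $\ord_{D_a}(v)\neq0$, then after extending scalars we may replace the generator $\{x_a\}$ by this class. The module is then induced to the exterior algebra on $v$, and it is acyclic at $v$ by Proposition~\ref{prop:torsion}(c). Finally, since $f$ vanishes on $S'$, we have $\ord_{D_a}(f)>0$ for some $a$. For this $a$, the rational linear form $\ord_{D_a}$ is non-zero, and its kernel does not contain $f$.
\end{proof}

Thus $\tau(C(S,E),f)$ trivializes $\det C(S,E)$. By Propositions~\ref{prop:torsion}(b) and~\ref{prop:rational}, applied to two functions at a time, {\em this trivialization does not depend on $f$}.

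\begin{proposition}\label{prop:laumon}
For every smooth quasi-projective variety $U$ and every $E\in\DM(U)$ there is a canonical isomorphism
$$\kappa_U(E):\lambda_c(U,E)\stackrel{\sim}{\too}\lambda(U,E)\,.$$
It is the identity if $U$ is projective, it is multiplicative on cofiber sequences, and $\kappa_U(g_*E')=\kappa_{U'}(E')$ for every projective morphism $g:U'\to U$.
\end{proposition}
\begin{proof}
Choose a compactification $j:U\to\overline{U}$ whose boundary $i:D\to\overline{U}$ is the support of an effective Cartier divisor. We have a cofiber sequence
$$p_{U!}E\too p_{U*}E\too p_{D!}\,i^*j_*E\,.$$
Stratify $D$ so that it has a single equation in a neighborhood of each stratum $S$. The determinant line of the third term is $\bigotimes_S\det C(S,E)$, and we have just trivialized each factor. This defines $\kappa_U(E)$.

The multiplicativity of the torsion shows that $\kappa_U(E)$ is multiplicative in $E$, and that it does not change when the stratification is refined. Given $g:U'\to U$, choose a compactification of $U'$ which maps to $\overline{U}$, and pull back the strata and their equations. Proper base change identifies the corresponding modules, so $\kappa_U(g_*E')=\kappa_{U'}(E')$. Any two compactifications are dominated by a third, so the case $g=\mathrm{id}$ shows that $\kappa_U$ is independent of $\overline{U}$.
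\end{proof}

For $U$ smooth and quasi-projective, Poincar\'e duality identifies $\lambda(U)$ with the conjugate dual of $\lambda_c(U)$. Composing with $\kappa_U:=\kappa_U(\one)$, we get a non-degenerate sesquilinear form on the line $\lambda_c(U)$. Its value on any generator is a well-defined element $\delta(U)\in\Gamma$. This is multiplicative on disjoint unions, and it equals $\disc(U)$ when $U$ is projective.

\begin{proposition}\label{prop:divisor}
If $i:Z\to U$ is a smooth divisor, with open complement $h:U'\to U$, then $\delta(U)=\delta(U')\delta(Z)$.
\end{proposition}
\begin{proof}
The cofiber sequences $h_!\one\to\one\to i_*\one$ and $\one\to h_*\one\to i_*\one(-1)[-1]$ give
$$\lambda_c(U')=\lambda_c(U)\otimes\lambda_c(Z)^{-1}\,,\qquad\lambda(U')=\lambda(U)\otimes\lambda(Z)^{-1}\,.$$
Up to a twist and a rotation, the two sequences are exchanged by Verdier duality. By (3), the choice of purity isomorphisms only affects rational factors. So these two identifications are compatible with Poincar\'e duality, and it suffices to prove that $\kappa_{U'}=\kappa_U\otimes\kappa_Z^{-1}$.

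Choose a compactification $\overline{U}$ in which $D:=\overline{U}\setminus U$ and the closure of $Z$ are both supports of effective Cartier divisors. It is also a compactification of $U'$. Stratify $D$ and $Z$ separately. Along a stratum of $D$ we may compute the trivialization with a local equation of $D$, instead of one of $D\cup Z$. Hence $\kappa_{U'}$ is the composite
$$\lambda_c(U,h_!\one)\stackrel{\alpha}{\too}\lambda_c(U,h_*\one)\xrightarrow{\ \kappa_U(h_*\one)\ }\lambda(U,h_*\one)\,,$$
where $\alpha$ comes from the trivialization of $\lambda_c(Z,i^*h_*\one)$ given by the strata of $Z$. By Proposition~\ref{prop:laumon}, the second map is $\kappa_U\otimes\kappa_Z^{-1}$.

The composite $h_!\one\to\one\to h_*\one$ yields the cofiber sequence
$$\one\too i^*h_*\one\too\one(-1)[-1]$$
on $Z$, so that $\lambda_c(Z,i^*h_*\one)=\lambda_c(Z)\otimes\lambda_c(Z)^{-1}$. On a stratum near which $Z$ has a reduced equation $x$, the class $\{x\}$ splits this sequence and exhibits $i^*h_*\one$ as the module induced from $\one$. By Proposition~\ref{prop:torsion}(c), our trivialization is the tautological one. So $\alpha$ is the identity of $\lambda_c(U)\otimes\lambda_c(Z)^{-1}$.
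\end{proof}

We now extend $\delta$ to all varieties. Suppose, by induction, that it has been extended additively to the varieties of dimension $<n$. We claim that
\begin{equation}\label{eq:additive}
\delta(U)=\delta(U\setminus Z)\,\delta(Z)
\end{equation}
whenever $U$ is smooth and quasi-projective of pure dimension $n$, and $Z\subset U$ is closed, reduced and of dimension $<n$. Argue by induction on $\dim Z$. By Bertini's theorem, a general hypersurface section $H\supset Z$ of large degree is smooth outside $Z$ and at the generic points of $Z$. Its singular locus $Z'\subset Z$ thus has dimension $<\dim Z$, so $\delta(U)=\delta(U\setminus Z')\delta(Z')$. Proposition~\ref{prop:divisor} gives
$$\delta(U\setminus Z')=\delta(U\setminus H)\,\delta(H\setminus Z')\,,\qquad\delta(U\setminus Z)=\delta(U\setminus H)\,\delta(H\setminus Z)\,.$$
These equalities and additivity in dimension $<n$ imply \eqref{eq:additive}.

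For any variety $X$ of dimension $n$, choose a smooth quasi-projective open subset $U$ of pure dimension $n$ with $\dim(X\setminus U)<n$, and put $\delta(X):=\delta(U)\delta(X\setminus U)$. By \eqref{eq:additive}, this is independent of $U$ and additive. This proves item (i).

For item (ii), let $g:U\times\bbP^1\to U$ be the projection, with $U$ smooth. Then $g_*\one=\one\oplus\one(-1)[-2]$, and Poincar\'e duality along the fibers exchanges the two summands. By Proposition~\ref{prop:laumon} we get $\delta(U\times\bbP^1)=\delta(U)^2$, and hence $\delta(U\times\bbA^1)=\delta(U)$. \qed

\subsection*{Proof of Theorem~\ref{thm:main2}}
Let $G$ be a finite group and $\tB\to B$ a $G$-torsor of quasi-projective $k$-varieties. For a finite $G$-set $S$ put $B_S:=(\tB\times S)/G$. The assignment $S\mapsto[B_S]$ defines an additive map $\beta$ from the Burnside ring of $G$ to $\cM_k$. Let $I$ be the ideal of the Burnside ring formed by the differences $[S]-[S']$ such that the $G$-lattices $\bbZ[S]$ and $\bbZ[S']$ are isomorphic.

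\begin{proposition}\label{prop:tori}
We have $\beta(I)\subset\bigcap_m\Fil^m$.
\end{proposition}
\begin{proof}
Let $S$ have $n$ elements. The $B$-torus $\bbT_S:=(\tB\times\bbG_m^S)/G$ depends only on the lattice $\bbZ[S]$. We first recall the computation of its class; compare \cite{Rokaeus,Bergh}.

Let $P_{r,j}$ be the $G$-set of chains $S=S_0\supsetneq\cdots\supsetneq S_r$ with $|S_r|=n-j$, and put $c_j(S):=\sum_r(-1)^r[P_{r,j}]$. Let $V_r$ and $U_r$ be the twists by $\tB$ of $\coprod\bbA^{S_r}$ and $\coprod\bbG_m^{S_r}$, where the unions run over all chains of length $r$. Stratifying by the set of non-zero coordinates gives $[V_r]=[U_r]+[U_{r+1}]$. Moreover $U_0=\bbT_S$, and $V_r$ is a disjoint union of vector bundles of rank $n-j$ over the varieties $B_{P_{r,j}}$. Therefore
\begin{equation}\label{eq:torus}
[\bbT_S]=\sum_{j}\beta(c_j(S))\,\bbL^{n-j}\,.
\end{equation}
An element of the Burnside ring is determined by its numbers of fixed points under the subgroups $H\subset G$. By Hall's formula for the M\"obius function of the lattice of $H$-stable subsets of $S$, counting $H$-fixed points sends $\sum_jc_j(S)t^j$ to $\prod_{O\in S/H}(1-t^{|O|})$. Hence
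$$\sum_jc_j(S)\,t^j=\Big(\sum_j[\Sym^jS]\,t^j\Big)^{-1}\,.$$
In particular $c_0(S)=1$ and $c_1(S)=-[S]$.

Suppose now that $\bbZ[S]\simeq\bbZ[S']$. Since $\bbZ[\Sym^jS]=\Sym^j\bbZ[S]$, we get $c_j(S)-c_j(S')\in I$ for all $j$. Since $\bbT_S\simeq\bbT_{S'}$, formula \eqref{eq:torus} gives
$$\beta([S]-[S'])=\sum_{j\geq2}\beta\big(c_j(S)-c_j(S')\big)\,\bbL^{1-j}\,.$$
So $\beta(I)\subset\Fil^m$ implies $\beta(I)\subset\Fil^{m+1}$. The first inclusion holds for $m=-\dim B$.
\end{proof}

From now on, $G$ is the dihedral group of order $130$, realized as the group of maps $x\mapsto ax+b$ of $\bbZ/65$ with $a=\pm1$. Put $\rho(x):=x+1$ and $\sigma(x):=-x$. The group $G$ acts on $Z_d:=\bbZ/d$ for every $d\mid65$, and on $\Sigma:=\{\pm1\}$ through $a$. Consider the element
$$\theta:=\big([Z_{65}]-[Z_{13}]-[Z_5]+[Z_1]\big)\big(2-[\Sigma]\big)\,.$$
The next argument is an algebraic form of the use of maps of coprime degrees to build contractible $G$-complexes; see \cite{Oliver}.

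\begin{proposition}\label{prop:relation}
There are $G$-sets $S_\pm$ with $\theta=[S_+]-[S_-]$ and $\bbZ[S_+]\simeq\bbZ[S_-]$.
\end{proposition}
\begin{proof}
Let $Q_d$ be the two-term complex of permutation lattices
$$\bbZ[Z_d\times\Sigma]\too\bbZ[Z_d]\oplus\bbZ[Z_d]\,,\qquad(x,e)\mapsto([x],[x+e])\,.$$
The projections define a double complex $Q_{65}\to Q_{13}\oplus Q_5\to Q_1$, with one sign changed. Its total complex $Q$ has Euler characteristic $\theta$.

Over the ring $\bbZ[y]/(y^d-1)$, the differential of $Q_d$ is a $2\times2$ matrix with determinant $y^{-1}-y$. Let $d\in\{1,13\}$. After inverting $5$, the map $Q_{5d}\to Q_d$ is an equivariantly split surjection, and its kernel is given by the same matrix over
$$\bbZ[1/5][y]/(1+y^d+\cdots+y^{4d})\,.$$
There $y^{-1}-y$ is a unit: in a residue field, $y^2=y^{5d}=1$ would force $y=1$ and then $5=0$. Hence $Q[1/5]$ is equivariantly contractible. By symmetry, so is $Q[1/13]$.

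In the homotopy category of permutation lattices, the identity of $Q$ is thus killed by a power of $5$ and by a power of $13$. So $Q$ has an equivariant contraction $h$. If $\partial$ is the differential of $Q$, then $(\partial+h)^2=1+h^2$ is unipotent. Therefore $\partial+h$ is an isomorphism from the even part of $Q$ to its odd part.
\end{proof}

Next we choose the abelian variety $A$. Let $\zeta$ be a primitive $65$th root of unity. Put $K:=\bbQ(\zeta+\zeta^{-1})$, a totally real Galois field of degree $24$, and $\epsilon:=-(\zeta-\zeta^{-1})^2\in K$.

\begin{proposition}\label{prop:abelian}
There is an ordinary, geometrically simple abelian variety $A$ over $\bbF_q$, with $q$ an odd power of $p$, such that:
\begin{itemize}
\item[(a)] $\mathcal{O}_K\subset\End(A)$, and the geometric endomorphism algebra $F$ of $A$ is a totally imaginary quadratic extension of $K$;
\item[(b)] the class of $\epsilon$ in $\Gamma$ is non-trivial.
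\end{itemize}
\end{proposition}
\begin{proof}
Choose primes $r\equiv8$ and $r'\equiv1$ modulo $65$, different from $p$, and a place $v$ of $K$ above $r$. Since $8^2\equiv-1$, the field $K_v$ is the unramified quadratic extension of $\bbQ_r$, and $v$ is inert in $\bbQ(\zeta)$. So every rational $r$-adic unit is a square in $K_v$, whereas the unit $\epsilon$ is not. The prime $r'$ splits completely in $K$.

By the Chinese remainder theorem, there is $a\in\mathcal{O}_K$ such that:
\begin{itemize}
\item $a\equiv1$ modulo $p$;
\item $a^2\equiv4p+r$ modulo $v^2$;
\item $a^2-4p$ is a non-square modulo one prime above $r'$, and a non-zero square modulo each of the others.
\end{itemize}
Choose an odd power $q$ of $p$, with $q\equiv p$ modulo $r^2r'$, so large that $a^2-4q$ is totally negative. Let $\pi$ be a root of $x^2-ax+q$, and put $F:=K(\pi)$. Then $\pi$ is a Weil $q$-number, and at every place above $p$ exactly one of $\pi$ and $\overline{\pi}$ is a unit.

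We claim that $\bbQ(\pi^m)=F$ for every $m\geq1$. Since $\pi^m\neq\overline{\pi}^m$, the field $F':=\bbQ(\pi^m)$ is a CM field. Its real subfield $K'$ lies in $K$, and $F=K\otimes_{K'}F'$. Every element of $\mathrm{Gal}(K/K')$ therefore extends to $F$, and so fixes the unique prime above $r'$ which is inert in $F$. Hence $K'=K$, which proves the claim.

By the Honda--Tate theorem \cite{Tate}, $\pi$ is the Frobenius of an ordinary, geometrically simple abelian variety $A$ with geometric endomorphism algebra $F$. After an isogeny we may assume that $\mathcal{O}_K\subset\End(A)$. This proves (a).

The Rosati involution is complex conjugation. By construction $F_v=K_v(\sqrt{r})$, which is tamely ramified over $K_v$. Its norm group contains the squares and $-r$, and hence all of $\bbQ^\times$. It does not contain the non-square unit $\epsilon$. This proves (b).
\end{proof}

Let $G$ act $\mathcal{O}_K$-linearly on $\bbZ[\zeta]$, with $\rho$ acting by multiplication by $\zeta$ and $\sigma$ by complex conjugation. The last part of the next proof deals with a case of the specialization problem studied by Cadoret and Tamagawa \cite{CaT}.

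\begin{proposition}\label{prop:curve}
There is a $G$-torsor $\tB\to B$ of smooth projective curves over $\bbF_p$ with the following properties. Over $\overline{\bbF}_p$, the curve $\tB$ has an odd number of connected components. Each of them is $G$-stable, and its Jacobian $J$ satisfies
$$\Hom(J,A)\otimes\bbQ\simeq F\otimes_K\bbQ(\zeta)$$
as an $F[G]$-module.
\end{proposition}
\begin{proof}
The group $G$ acts on the abelian variety $A':=A\otimes_{\mathcal{O}_K}\bbZ[\zeta]$ of dimension $48$, freely outside a closed subset of dimension $24$. The trace form shows that $\Hom(A',A)\otimes\bbQ\simeq F\otimes_K\bbQ(\zeta)$.

We work over the infinite field which is the union of the extensions of $\bbF_q$ of odd degree. A general complete intersection surface $Y\subset A'/G$ misses the branch locus and is smooth. Its preimage $\tY\subset A'$ is a $G$-torsor over $Y$, and a complete intersection of ample divisors. By the weak Lefschetz theorem, $\tY$ is geometrically connected and $H^1(\tY)=H^1(A')$, where $H^*$ is $\ell$-adic cohomology for some $\ell\neq p$. Choose a Lefschetz pencil on $Y$; see \cite[Exp.~XVII]{SGA7}. Replacing $q$ and $\pi$ by an odd power, we may assume that all of this is defined over $\bbF_q$.

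The pencil lifts to a pencil of geometrically connected nodal $G$-curves $\tB_t\subset\tY$, which are smooth for $t$ in a dense open subset $T\subset\bbP^1$. Let $\cV$ be the lisse $\overline{\bbQ}_\ell$-sheaf on $T$ with fibers $H^1(\tB_t)/H^1(A')$, and let $\cG$ be the Zariski closure of its geometric monodromy group. By \cite[1.3.9 and 3.4.1]{WeilII}, the geometric monodromy representation on $H^1(\tB_t)$ is semi-simple, and the identity component of $\cG$ is a semi-simple group. The local monodromies are unipotent, because the fibers are nodal. Since $\bbP^1$ is simply connected, $\cG$ is connected. By the global invariant cycle theorem, the invariants of $H^1(\tB_t)$ are $H^1(\tY)$. So $\cG$ acts trivially on no non-zero subquotient of $\cV$.

Put $\cW:=\cV\otimes\pi^{-\deg}$. We claim that there is a closed point $t\in T$ of odd degree whose Frobenius has no root of unity as an eigenvalue on $\cW$.

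Suppose not. The Frobenius eigenvalues on $\cW$ are algebraic numbers of bounded degree, so those which are roots of unity lie in a fixed group $\mu_M$. Let $\gamma\in\pi_1(T)$ have degree $1$. By Chebotarev's theorem, every element of the coset $\gamma\cG$ has an eigenvalue in $\mu_M$ on $\cW$. This coset is irreducible, so the same is true for one irreducible constituent $\cW_1$ of $\cW$.

Since $\cG$ is semi-simple, some $g\in\gamma\cG$ acts on $\cG$ by an automorphism of finite order $e$. Then $g^e$ commutes with $\cG$ and with $\gamma$, so it acts on $\cW_1$ by a scalar. This scalar is a root of unity, because $g$ has an eigenvalue in $\mu_M$. Hence $\det\cW_1$ has finite order.

At any closed point $t$, the Frobenius eigenvalues on $\cW_1$ have the form $\alpha/\pi^{\deg t}$, with $\alpha$ a Weil $q^{\deg t}$-number. At a place above $p$, the valuation of $\pi^{\deg t}$ is either $0$ or that of $q^{\deg t}$, and these are the extreme possible values for $\alpha$. So the valuations of the eigenvalues are all $\geq0$ or all $\leq0$. Their sum is zero, and hence they all vanish. The eigenvalues are therefore units of absolute value $1$ in every complex embedding, and so lie in $\mu_M$. By Chebotarev's theorem again, the same holds for the eigenvalues of every element of $\cG$. Thus $\cG$ acts trivially on $\cW_1$. This contradiction proves the claim.

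For $t$ as in the claim, the kernel of the surjection $\mathrm{Jac}(\tB_t)\to A'$ has no geometric isogeny factor $A$. So the Jacobian of $\tB_t$ has the required property. Let $\tB$ be $\tB_t$ regarded as a curve over $\bbF_p$, and let $B:=\tB/G$. The geometric components of $\tB$ are Frobenius twists of $\tB_t$, and their number is odd. Their Jacobians are $G$-equivariantly isogenous to that of $\tB_t$.
\end{proof}

Let $C_\pm$ be the base change of $B_{S_\pm}$ to $k$. Item (i) of Theorem~\ref{thm:main2} follows from Propositions~\ref{prop:tori} and~\ref{prop:relation}.

A $G$-equivariant map $\bbZ[S]\to\bbZ[S']$ is an integral combination of orbits in $S\times S'$. It thus defines an integral combination of open and closed subschemes of $B_S\times_BB_{S'}$. Taking their cycles, or their structure sheaves, gives a correspondence from $B_S$ to $B_{S'}$. Since all the maps to $B$ are finite \'etale, composition of these correspondences is multiplication of matrices. Item (iii) therefore follows from Proposition~\ref{prop:relation}.

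For item (ii) we may assume that $k$ is algebraically closed. We apply Theorem~\ref{thm:main} to the abelian variety $A$ of Proposition~\ref{prop:abelian}. For a curve with Jacobian $J$, the space $W$ is $\Hom(J,A)\otimes\bbQ$. The group $G$ preserves the form $b$ on $W(\tB)$. For $H\subset G$, pull-back identifies $W(\tB/H)$ with $W(\tB)^H$ and multiplies the form by $|H|$.

By Proposition~\ref{prop:curve}, $W(\tB)$ is an orthogonal sum of an odd number $m$ of copies of $F\otimes_K\bbQ(\zeta)$. No non-trivial power of $\rho$ has a non-zero invariant vector in it. So the only terms of $\theta$ which contribute are $Z_{65}=G/\langle\sigma\rangle$ and $Z_{65}\times\Sigma=G$, and
$$\delta([C_+]-[C_-])=\disc(\tB/\langle\sigma\rangle)^2\cdot\disc(\tB)^{-1}\,.$$
In each of the $m$ summands, choose a generator $w$ of the line fixed by $\sigma$, and put $w':=(\rho-\rho^{-1})w$. Then $\sigma w'=-w'$, so $(w,w')$ is an orthogonal basis of the summand. The adjoint of $\rho-\rho^{-1}$ is its negative, and hence
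$$b(w',w')=b(w,-(\rho-\rho^{-1})^2w)=\epsilon\,b(w,w)\,.$$
Each summand thus contributes $b(w,w)^2/(\epsilon\,b(w,w)^2)=\epsilon^{-1}$, and we obtain
\begin{equation}\label{eq:value}
\delta([C_+]-[C_-])=\epsilon^{-m}\,.
\end{equation}
Since $\epsilon^2=\epsilon\overline{\epsilon}\in\Nm$ and $m$ is odd, this is non-trivial in $\Gamma$ by Proposition~\ref{prop:abelian}(b). \qed

\subsection*{Proof of Theorem~\ref{thm:main3}}
Let $k$ be algebraically closed, let $A$ and $F$ be as in \S1, and put $g:=\dim A$. We first construct a homomorphism
$$\delta':K_0^{(2)}(k)\too F^\times/\Nm\,.$$
Given a smooth and proper dg category $\cA$, let $R(\cA)$ be the quotient of $K_0(\cA\otimes\perf(A))\otimes\bbQ$ by the kernel of the Euler form $\chi$. The left and right kernels agree because of the Serre functor. The space $R(\cA)$ is finite-dimensional. In characteristic zero this holds because $\chi$ factors through Hochschild homology, and in positive characteristic it is proved in \cite{Positive}.

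The ring of correspondences $CH^*(A\times A)\otimes\bbQ\simeq K_0(A\times A)\otimes\bbQ$ acts on $R(\cA)$ by Fourier--Mukai functors. The tangent bundle of $A$ is trivial. So the formula for the kernel of an adjoint functor shows that the $\chi$-adjoint of $\xi\in CH^{g+j}(A\times A)\otimes\bbQ$ is $(-1)^j$ times its transpose.

We use the canonical projectors $\pi_i$ of $A$ \cite{DM}, for which the transpose of $\pi_i$ is $\pi_{2g-i}$. We also use the Lefschetz isomorphism $L^{g-1}$ from $h^1(A)$ to a twist of $h^{2g-1}(A)$, given by the polarization \cite{Kunnemann}. It follows that
$$(x,y)\mapsto\chi(x,L^{g-1}y)$$
is a non-degenerate pairing on the $F$-vector space $W'(\cA):=\pi_1R(\cA)$, for which the adjoint of an element of $F$ is its Rosati conjugate. This pairing is the trace from $F$ to $\bbQ$ of a unique sesquilinear form. Let $\delta'(\cA)$ be the determinant of that form.

A semi-orthogonal decomposition of $\cA$ induces one of $\cA\otimes\perf(A)$, which is preserved by the above functors. It gives a direct sum decomposition of $W'(\cA)$ in which the form is block triangular. So $\delta'$ is well defined on $K_0^{(2)}(k)$.

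For a smooth projective curve $C$ with Jacobian $J$, the space $W'(\perf(C))$ is the space $\Hom(J,A^\vee)\otimes\bbQ$ of divisorial correspondences. By Riemann--Roch, the pairing above is, up to sign, the intersection pairing against the $(g-1)$st power of the polarization of $A$.

Suppose now that $k$ is any field of positive characteristic. By Theorem~\ref{thm:main2}(iii), the class $[\perf(C_+)]-[\perf(C_-)]$ lies in the kernel of \eqref{eq:secondary}. Extend scalars to an algebraic closure of $k$. The group $G$ preserves the form on $W'(\perf(\tB))$. Pull-back identifies $W'(\perf(\tB/H))$ with its $H$-invariants and multiplies the form by $|H|$. So the computation leading to \eqref{eq:value} applies without change, and $\delta'$ takes the non-trivial value $\epsilon^{-m}$ on this class, modulo $\bbQ^\times$.

Finally, let $k=\bbC$. Let $(A,\phi)$ be a very general principally polarized abelian surface with real multiplication by $\bbZ[\sqrt3]$, so that $F=\bbQ(\sqrt3)$ and $\Nm=(F^\times)^2$. The unit $u:=2+\sqrt3$ is totally positive and is not a square. Hence $\phi u$ is a second principal polarization. Since $A$ is simple, $\phi$ and $\phi u$ exhibit it as the Jacobian of two curves $C$ and $C'$ of genus $2$; such pairs go back to Humbert.

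The spaces $W'(\perf(C))$ and $W'(\perf(C'))$ are both the $F$-line $\Hom(A,A^\vee)\otimes\bbQ$, and their forms differ by the factor $u^{\pm1}$. So $C$ and $C'$ have different classes in $K_0^{(2)}(\bbC)$.

On the other hand, the integral Chow motive of a complex curve depends only on its unpolarized Jacobian. Choose mutually inverse divisorial correspondences between $C$ and $C'$, and lift them to classes in $K_0(C\times C')$ supported in dimension $1$. Each of the two composites differs from the identity by a class supported in dimension $0$. Such a class has square zero under composition, so the lifts are isomorphisms of noncommutative motives. Hence $[\perf(C)]-[\perf(C')]$ is a non-zero element of the kernel of \eqref{eq:secondary}. \qed

\end{document}
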